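\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\lE}{\mathbb E^{\log}}
\renewcommand{\P}{\mathbb P}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
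\newcommand{\bw}{\mathbf w}
\newcommand{\Ent}{\mathrm H}

\begin{document}

\title[The modular Erd\H{o}s discrepancy problem]{Sums along homogeneous progressions and the modular Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the modular Erd\H{o}s discrepancy conjecture of the Polymath5 project: if no term of an integer sequence is divisible by the prime $q$, then its sums along homogeneous arithmetic progressions represent every residue class modulo $q$. A single common difference suffices, and there are versions for composite moduli and for sequences in arbitrary groups. For sequences of signs we recover a theorem of Tao, with no reduction to multiplicative functions. The main step is to find two blocks of the sequence, read along homogeneous progressions, that differ in exactly one letter. For this we use the entropy decrement argument, multiple ergodic theorems along the primes, and a connectedness argument on nilmanifolds.
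\end{abstract}

\maketitle

\section{Introduction and main results}

Given a sequence $f\colon\N\to\Z$, consider its sums along homogeneous arithmetic progressions
$$
S_d(n):=f(d)+f(2d)+\cdots+f(nd),\qquad d,n\in\N.
$$
Erd\H{o}s \cite{E57} asked whether these sums must be unbounded when $f$ takes the values $\pm1$. Tao \cite{T16b} proved that they must, and that the same is true for unit vectors in a Hilbert space. His proof starts from a Fourier analytic reduction to multiplicative functions, found in the Polymath5 project \cite{Pol}. It then applies the logarithmically averaged two-point Elliott conjecture \cite{T16a}, which in turn depends on work of Matom\"aki, Radziwi{\l}{\l}, and Tao \cite{MR16,MRT15}.

A strengthening of Erd\H{o}s' problem, in which the size of the sums plays no role, was proposed in the course of Polymath5 (see \cite{Go12,Pol}).

\begin{conjecture}[Modular Erd\H{o}s discrepancy problem]
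Let $q$ be a prime and suppose that no value of $f\colon\N\to\Z$ is divisible by $q$. Then for every $c\in\Z$ there exist $d,n\in\N$ such that $S_d(n)\equiv c\pmod q$.
\end{conjecture}

For sequences of signs the sums move in unit steps, so this special case, taken over all $q$, is equivalent to the unboundedness proved by Tao. This settles $q\leq3$. To our knowledge the conjecture has remained open in general. The difficulty is that the omission of one residue class is not a bound on a norm. Detecting it with characters leads to correlations of unbounded order, about which two-point estimates say nothing.

In this article we prove the conjecture (Theorem~\ref{T:modular}). We also show that it reflects a property of all groups: if the partial products along each homogeneous progression take boundedly many values, then along some progression they fill a coset of a non-trivial subgroup, provided no term is the identity (Theorems~\ref{T:abelian} and \ref{T:groups}).

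\subsection{Definitions and notation}
We write $[N]:=\{1,\dots,N\}$ and denote the set of primes by $\P$. For $A\subset\N$ infinite, $\E_{n\in A}$ is the limit as $N\to\infty$ of the averages over $A\cap[N]$. We also put
$$
\lE_{j\in[J]}\,a(j):=\Big(\sum_{j\in[J]}\frac1j\Big)^{-1}\sum_{j\in[J]}\frac{a(j)}j .
$$
The upper density of $A\subset\N$ is $\limsup_{N\to\infty}|A\cap[N]|/N$.

If $f$ takes values in a group, we let $S_d(n):=f(d)f(2d)\cdots f(nd)$ and
$$
R_d:=\{S_d(n)\colon n\in\N\}.
$$
Abelian groups are written additively. An element $c$ is \emph{frequent at step $d$} if the set $\{n\colon S_d(n)=c\}$ has positive upper density.

\begin{definition}
A word $\bv=v_1\cdots v_s$ \emph{occurs in $f$ at step $d$ and position $n$} if $f(d(n+j))=v_j$ for all $j\in[s]$. A word \emph{contains} $\bv$ if $\bv$ is a block of consecutive letters of it.
\end{definition}

\subsection{Sums modulo an integer}
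Our first result contains the conjecture.

\begin{theorem}\label{T:modular}
Let $q\in\N$ and suppose that all values of $f\colon\N\to\Z$ are coprime to $q$. Then there exists $d\in\N$ such that for every $c\in\Z$ the set
$$
\{n\in\N\colon S_d(n)\equiv c\!\!\pmod q\}
$$
has positive upper density.
\end{theorem}

\begin{remarks}
$\bullet$ Terms equal to zero cannot be allowed. For the non-principal character modulo $3$ all the sums lie in $\{-1,0,1\}$.

$\bullet$ For composite $q$ it is not enough that the terms be non-zero modulo $q$, as constant sequences show.
\end{remarks}

Compactness of $((\Z/q\Z)^\times)^\N$ gives the first part of the next statement, and the identity $S_d(n)=f(d)S_1(n)$ gives the second.

\begin{corollary}
Let $q\in\N$.
\begin{enumerate}[(i)]
\item There exists $N\in\N$ such that for every $f\colon[N]\to(\Z/q\Z)^\times$ we have $\{S_d(n)\colon 1\leq n\leq N/d\}=\Z/q\Z$ for some $d\in[N]$.
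\item If $f\colon\N\to\Z$ is completely multiplicative with values coprime to $q$, then its partial sums visit every residue class modulo $q$ along a set of positive upper density.
\end{enumerate}
\end{corollary}

\subsection{Sequences with values in groups}
Theorem~\ref{T:modular} follows by taking $G=\Z/q\Z$ in the next result.

\begin{theorem}\label{T:abelian}
Let $G$ be an Abelian group and let $f\colon\N\to G$ satisfy $\sup_d|R_d|<\infty$. Then there exist $d\in\N$, a value $a$ of $f$, and a coset of the cyclic group $\langle a\rangle$, all of whose elements are frequent at step $d$.
\end{theorem}

Constant sequences show that no larger subgroup can be guaranteed. Without commutativity we have the following.

\begin{theorem}\label{T:groups}
Let $G$ be any group and let $f\colon\N\to G\setminus\{1_G\}$ satisfy $\sup_d|R_d|<\infty$. Then there exist $d\in\N$ and a left coset of a non-trivial finite subgroup of $G$, all of whose elements are frequent at step $d$.
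\end{theorem}

In particular $\sup_d|R_d|=\infty$ for every sequence of non-identity elements of a torsion-free group. For $G=\Z$ this includes the affirmative answer to the question of Erd\H{o}s.

\subsection{Blocks that differ in one letter}
The results above come from a dichotomy that has nothing to do with groups. Its full form is Proposition~\ref{P:dichotomy}, and here is a simple instance.

\begin{theorem}\label{T:letter}
Let $f$ be a sequence with values in a finite set and let $K\in\N$. Among the words of length $2K+1$ that occur in $f$ at some step, either one is constant, or two differ in the middle letter and nowhere else.
\end{theorem}

\subsection{Proof strategy}
Let $q$ be prime and suppose that every $R_d$ misses a class modulo $q$. Among the words that occur in $f$, in a suitable statistical sense, choose a word $\bw$ whose partial sums take as many values as possible. If a letter has a copy of $\bw$ somewhere on each side, then the two copies must visit the same proper subset of $\Z/q\Z$. Such a subset is not invariant under any non-zero translation. Hence the letter is determined by the other letters of the block.

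Now fix an integer and choose at random a progression through it. We show that with probability bounded below the progression carries $\bw$ on both sides, at a bounded distance. The value of $f$ at our integer can then be read from the probabilities of the surrounding patterns. In an ergodic model these probabilities are close to continuous functions on a nilmanifold. On the multiples of a highly divisible number $M$ only one connected component of the nilmanifold is seen. So $f$ is nearly constant on those multiples, and then its sums visit every class.

The steps of our random progressions are $gp$, where $p$ is a large prime and $g$ divides $M$. The entropy decrement argument of Tao \cite{T16a}, in the conditional form of Tao and Ter\"av\"ainen \cite{TT19}, lets us ignore the requirement that $p$ divide the terms. Progressions with prime steps are then handled through a measure studied by Frantzikinakis and Host \cite{FH18}. The purpose of the factor $g$ is to control approximation errors uniformly in $M$; see Lemma~\ref{L:approx}.

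Comparing blocks around highly divisible integers is suggested by the examples of Borwein, Choi, and Coons \cite{BCC10} and their treatment in \cite{T16b}. The use of higher order Fourier analysis on functions that can be recovered from random progressions has a parallel in the work of Bhattacharyya and Gopi on locally correctable codes \cite{BG17}. We do not use \cite{MR16} or \cite{MRT15}. Our deep inputs are the Host--Kra structure theorem and the Gowers uniformity of the primes.

\subsection{Some open problems}
Our argument is qualitative. It also says little about the distribution of the sums.

\begin{problem}
Under the hypothesis of Theorem~\ref{T:modular}, is it true that for every $\varepsilon>0$ there exists $d$ such that, for infinitely many $N$, the distribution of $(S_d(n)\bmod q)_{n\in[N]}$ is within $\varepsilon$ of uniform?
\end{problem}

\begin{problem}
Does Theorem~\ref{T:abelian} hold for non-Abelian groups?
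\end{problem}

\section{Background in ergodic theory}

\subsection{Systems and nilsystems}
By a \emph{system} $(X,\mu,T)$ we mean a homeomorphism $T$ of a compact metric space together with an invariant Borel probability measure. It is \emph{totally ergodic} if all positive powers of $T$ are ergodic. Factor maps are only required to be measurable.

A \emph{nilsystem} $(Z,m_Z,\tau)$ is the translation by an element $\tau$ of a nilpotent Lie group $L$ on a quotient $Z=L/\Gamma$ by a discrete cocompact subgroup, with the Haar measure $m_Z$. If it is ergodic, we may and do assume that $L$ is generated by $\tau$ and the identity component $L^0$. Then $Z$ has a finite number $r$ of connected components. They are the orbits of $L^0$, they are permuted cyclically by $\tau$, and $\tau^r$ is totally ergodic on each of them. See \cite{HK18} for these facts.

For an ergodic system, $\CZ$ denotes the $\sigma$-algebra spanned by all its Host--Kra factors. Each of these factors is an inverse limit of ergodic nilsystems \cite{HK05}, and we use this in the following form.

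\begin{theorem}\label{T:HK}
Let $(X,\mu,T)$ be ergodic, let $\phi_1,\dots,\phi_t\colon X\to[0,1]$ be $\CZ$-measurable, and let $\varepsilon>0$. Then there exist a factor map $\zeta\colon X\to Z$ to an ergodic nilsystem and continuous $\psi_i\colon Z\to[0,1]$ with $\|\phi_i-\psi_i\circ\zeta\|_{L^1(\mu)}\leq\varepsilon$ for $i\in[t]$.
\end{theorem}

\subsection{Progressions with prime steps}
The next theorem comes from \cite{FHK07,WZ12} combined with \cite{GT10,GT12,GTZ12}; see also \cite[Section~4]{FH18}.

\begin{theorem}\label{T:primes}
Let $(X,\mu,T)$ be ergodic, $I\subset\Z$ be finite, and $\phi_k\in L^\infty(\mu)$ for $k\in I$. Then the limit
\begin{equation}\label{E:nu}
\E_{p\in\P}\int\prod_{k\in I}\phi_k(T^{kp}x)\,d\mu(x)
\end{equation}
exists. It does not change if any of the $\phi_k$ is replaced by $\E(\phi_k|\CZ)$.
\end{theorem}

\begin{definition}
The \emph{prime joining} of $(X,\mu,T)$ is the probability measure $\nu$ on $X^\Z$ for which $\int\prod_{k\in I}\phi_k(x_k)\,d\nu$ is given by \eqref{E:nu}. For $g\in\N$ we define $\Delta_g\colon X^\Z\to X^\Z$ by $\Delta_g((x_k)_{k\in\Z}):=(x_{gk})_{k\in\Z}$.
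\end{definition}

This measure, taken from \cite{FH18}, is shift invariant, and each coordinate has law $\mu$. Note that $\E_\nu(\prod_k\phi_k(x_k)\,|\,x_0)$ is the weak limit in $L^2(\mu)$ of the averages of $\prod_k\phi_k\circ T^{kp}$. Thus, if the $\phi_k$ are lifted from a factor, this conditional expectation is lifted from the corresponding one for that factor.

We need three more known facts about such limits.

\begin{theorem}\label{T:nil}
Let $(X,\mu,T)$, $I$, $\phi_k$ be as in Theorem~\ref{T:primes} and put $c(n):=\int\prod_{k\in I}\phi_k(T^{kn}x)\,d\mu(x)$. All the limits below exist, and:
\begin{enumerate}[(i)]
\item If the system is a nilsystem on $L/\Gamma$ and $\gamma\in L$, then $\E_{n\in\N}\,c(n)$ does not change when every $\phi_k$ is replaced by $\phi_k\circ\gamma$.
\item If the system is totally ergodic, then $\E_{n\in\N}\,c(gn)=\E_{n\in\N}\,c(n)$ for all $g\in\N$.
\item If the system is a nilsystem with $r$ components, then
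$$\E_{p\in\P}\,c(p)=\E_{n\in\N,\,(n,r)=1}\,c(n).$$
\end{enumerate}
\end{theorem}

Part (i) follows from the limit formula of Ziegler \cite{Z05}, in the form given in \cite[Section~5]{BHK05} and \cite[Chapter~15]{HK18}. The limit is an integral against the Haar measure of the Hall--Petresco nilmanifold, and the Hall--Petresco group contains the diagonal of $L$. Part (ii) is from \cite[Section~6]{F04}, and Part (iii) is a case of \cite[Theorem~4.4]{FH18}.

\section{Reduction to an ergodic statement}

\subsection{Setup}
Let $\CA$ be a finite alphabet and $\Zh$ be the ring of profinite integers. We write $dy$ and $du$ for the Haar probability measures of $\Zh$ and of its unit group $\Zh^\times$.

\begin{definition}
An \emph{arithmetic system} is an ergodic system $(X,\mu,T)$ with continuous maps $F\colon X\to\CA$ and $\pi\colon X\to\Zh$ such that $\pi(Tx)=\pi(x)+1$.
\end{definition}

The image of $\mu$ under $\pi$ is necessarily the Haar measure. For $\phi\in L^\infty(\mu)$ we define $\tilde\phi$ on $\Zh$ by $\E(\phi|\pi)=\tilde\phi\circ\pi$. Every root of unity is an eigenvalue of $\Zh$, and the eigenvalues of an ergodic system are simple. So $\E(\cdot|\pi)$ is the projection onto the closed span of the eigenfunctions whose eigenvalues are roots of unity.

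For $d\in\N$ let $X_d:=\pi^{-1}(d\Zh)$ and let $\mu_d$ be $\mu$ conditioned on $X_d$. The system $(X_d,\mu_d,T^d)$ is induced by $T$ on $X_d$, hence is ergodic. With the maps $F$ and $\pi/d$ it is again an arithmetic system, and $(X_d)_{d'}=X_{dd'}$. Its prime joining $\nu_d$ is the image under $\Delta_d$ of $\nu$ conditioned on $x_0\in X_d$.

\begin{definition}
We denote by $\CW_d$ the set of words $v_1\cdots v_s$ for which
$$\nu_d\big(F(x_j)=v_j\text{ for all }j\in[s]\big)>0.$$
The \emph{language} of the arithmetic system is $\CW:=\bigcup_{d\in\N}\CW_d$.
\end{definition}

Each $\CW_d$ is closed under taking blocks of consecutive letters. The language of $X_d$ is the union of the $\CW_{d'}$ with $d\mid d'$.

\begin{lemma}\label{L:two}
Consider an arithmetic system and let $\phi\in L^\infty(\mu)$.
\begin{enumerate}[(i)]
\item For $k\neq0$ we have $\E_\nu(\phi(x_k)\,|\,x_0)=\int\tilde\phi(\pi(x_0)+ku)\,du$.
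\item The $\sigma$-algebra $\CI$ of shift invariant sets of $(X^\Z,\nu)$ is independent of $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Vinogradov's theorem $\E_{p\in\P}\,e^{2\pi ikp\beta}=0$ for irrational $\beta$. The spectral theorem therefore allows us to replace $\phi$ by $\tilde\phi\circ\pi$ in (i). For locally constant $\tilde\phi$ the identity is the prime number theorem in progressions. The general case follows by approximation in $L^2$.

For (ii), let $\phi$ be real with integral zero. The mean ergodic theorem and (i) give
$$
\|\E_\nu(\phi(x_0)|\CI)\|_2^2=\E_{k\in\N}\int\!\!\int\tilde\phi(y)\,\tilde\phi(y+ku)\,dy\,du.
$$
This vanishes because translation by any unit is ergodic on $\Zh$.
\end{proof}

Our main results will follow from two propositions. The first is a correspondence principle.

\begin{proposition}\label{P:corr}
For every $f\colon\N\to\CA$ there is an arithmetic system with the following property. For each $\bv\in\CW$ there exists $d\in\N$ such that $\bv$ occurs in $f$ at step $d$ on a set of positions of positive upper density.
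\end{proposition}

\begin{proposition}\label{P:dichotomy}
Consider an arithmetic system, a word $\bw\in\CW$, and a set $B\subset\CA$. Then at least one of the following holds.
\begin{enumerate}[(i)]
\item There exist letters $a\in B$, $b\in\CA\setminus B$, and words $\bu,\bv$, each containing $\bw$, such that $\bu a\bv$ and $\bu b\bv$ both belong to $\CW$.
\item For every $\eta>0$ there exists $M_0\in\N$ such that, for all multiples $M$ of $M_0$, the number $\mu_M(F\in B)$ is at most $\eta$ or at least $1-\eta$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main results}
We first note a consequence of alternative (ii). Suppose that it holds for every cell of a partition of $\CA$, and let $t\in\N$. Some cell has $\mu_M$-probability at least $1/|\CA|$. Taking $\eta$ small we get:
\begin{equation}\label{E:cell}
\text{for all sufficiently divisible $M$, some cell $B$ has }\mu_M(F\in B)>1-1/t.
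\end{equation}
For the partition into single letters, the union bound then shows that $\CW$ contains a constant word of length $t$.

\begin{proof}[Proof of Theorem~\ref{T:letter} assuming Propositions~\ref{P:corr} and \ref{P:dichotomy}]
Take the system of Proposition~\ref{P:corr} and any $\bw\in\CW$ of length $K$. If alternative (i) holds for some singleton $B$, we trim the two words that it provides. Otherwise we apply \eqref{E:cell} with $t=2K+1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:abelian} and \ref{T:groups} assuming Propositions~\ref{P:corr} and \ref{P:dichotomy}]
Since $R_1$ is finite, so is the set $\CA$ of values of $f$. Take the system of Proposition~\ref{P:corr}. For a word $\bv=v_1\cdots v_s$ let $\sigma(\bv)$ be the product of its letters in $G$, and let
$$
R(\bv):=\{1_G,\ v_1,\ v_1v_2,\ \dots,\ \sigma(\bv)\}.
$$
If $\bv$ occurs at step $d$ and position $n$, then $\{S_d(n),\dots,S_d(n+s)\}=S_d(n)R(\bv)$. As $S_d(n)$ takes finitely many values, for each $\bv\in\CW$ some left translate of $R(\bv)$ consists of elements that are frequent at one and the same step. So it suffices to find the required coset inside $R(\bv)$ for some $\bv\in\CW$. We also see that the numbers
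$$
m(d):=\max\{|R(\bv)|\colon \bv\in\CW_{d'},\ d\mid d'\}
$$
are finite. Choose $d_0$ that minimizes $m(d_0)$ and replace $X$ by $X_{d_0}$. Then $m(d)$ has the same value $m$ for every $d$.

Suppose that $\bu a\bv,\bu b\bv\in\CW$, where $\bu$ and $\bv$ contain a word $\bw$ with $|R(\bw)|=m$. We have
$$R(\bu a\bv)=R(\bu)\cup\sigma(\bu)\,a\,R(\bv).$$
The union has at most $m$ elements and each of its two parts has at least $m$, so the two parts coincide. The same is true with $b$ in place of $a$. Hence
\begin{equation}\label{E:stab}
a^{-1}b\,R(\bv)=R(\bv).
\end{equation}

We prove Theorem~\ref{T:groups}. Fix $\bw\in\CW$ with $|R(\bw)|=m$. If alternative (i) holds for some singleton $B$, then by \eqref{E:stab} the finite set $R(\bv)$ contains the non-trivial group $\langle a^{-1}b\rangle$. Otherwise $\CW$ contains a word $\bv$ consisting of $m$ copies of a letter $a\neq1_G$. The set $R(\bv)=\{1_G,a,\dots,a^m\}$ has at most $m$ elements, so it equals $\langle a\rangle$.

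We prove Theorem~\ref{T:abelian}. For each $i$ choose a multiple $d_i$ of $i!$ and $\bw_i\in\CW_{d_i}$ with $|R(\bw_i)|=m$. By deleting loops we see that each element of $R(\bw_i)$ is a sum of fewer than $m$ letters. So, after passing to a subsequence, all the $R(\bw_i)$ are equal to one set $R$. Let $H:=\{h\in G\colon h+R=R\}$. If $\bv\in\CW$ contains some $\bw_i$, then $R(\bv)$ is a translate of $R$ and has stabilizer $H$.

Partition $\CA$ according to cosets of $H$. By \eqref{E:stab}, alternative (i) fails for $\bw_1$ and every cell. By \eqref{E:cell} there exist $i$ and $a\in\CA$ with $\mu_{d_i}(F\in a+H)>1-1/m$. Apply the pointwise ergodic theorem and Lemma~\ref{L:two}(ii) to the system $X_{d_i}$. For $\nu_{d_i}$-almost every point, the letters of $a+H$ have frequency greater than $1-1/m$ in $(F(x_k))_{k\in\N}$, so $m$ of them appear consecutively. Hence some $\bv\in\CW_{d_i}$ contains both $\bw_i$ and such a run.

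The set $R(\bv)$ is $H$-invariant, so for some $c\in G$ it contains the cosets $c+ja+H$ for $0\leq j\leq m$. Since $|R(\bv)|=m$, two of these cosets coincide. Their union is therefore $c+\langle a\rangle+H$, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{P:corr}}
We use the following version of the entropy decrement argument of \cite{T16a,TT19}. Since we only deal with events of measure zero, no concentration inequality is needed.

\begin{lemma}\label{L:entropy}
Consider an arithmetic system and a word $v_1\cdots v_s$. For $p\in\P$ let
$$E_p:=\{x\in X\colon F(T^{jp}x)=v_j\text{ for all }j\in[s]\}.$$
If $\mu(E_p\cap X_p)=0$ for every $p$, then $\sum_{p\in\P}\mu(E_p)/p<\infty$.
\end{lemma}

\begin{proof}
For $i\geq0$ put $N_i:=(s+1)2^i$ and consider the random variables
$$
V_i:=(F(T^nx))_{0\leq n<N_i},\qquad \pi_p:=\pi(x)\bmod p,\qquad Y_i:=(\pi_p)_{p\leq2^i}.
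$$
Let $\Ent$ denote Shannon entropy and $h_i:=\Ent(V_i|Y_i)/N_i$. The $\sigma$-algebra generated by $Y_{i-1}$ is $T$-invariant. Splitting $V_i$ into two halves therefore gives $\Ent(V_i|Y_{i-1})\leq N_ih_{i-1}$. The $\pi_p$ are independent and uniformly distributed, so
\begin{align*}
N_i(h_{i-1}-h_i)&\geq\Ent(V_i|Y_{i-1})-\Ent(V_i|Y_i)
=\Ent(Y_i|Y_{i-1})-\Ent(Y_i|V_i,Y_{i-1})\\
&\geq\sum_{2^{i-1}<p\leq2^i}\big(\log p-\Ent(\pi_p|V_i)\big).
\end{align*}
For $p\leq2^i$ the set $D_p:=\{0\leq n<p\colon T^nx\in E_p\}$ is determined by $V_i$. By hypothesis, almost surely $\pi_p\not\equiv-n\pmod p$ for all $n\in D_p$. Hence
$$
\Ent(\pi_p|V_i)\leq\int\log(p-|D_p|)\,d\mu\leq\log p-\int\frac{|D_p|}p\,d\mu=\log p-\mu(E_p).
$$
It follows that $\sum_{2^{i-1}<p\leq2^i}\mu(E_p)/p\leq2(s+1)(h_{i-1}-h_i)$. We sum over $i\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:corr}]
Extend $f$ to $\Z$ in any way. On $X:=\CA^\Z\times\Zh$ let $T$ act by the shift in the first coordinate and by adding $1$ in the second. Let $F(\omega,y):=\omega(0)$ and $\pi(\omega,y):=y$. Let $\mu'$ be a weak-star limit point of the measures $\frac1N\sum_{n\in[N]}\delta_{T^n(f,0)}$. The sets
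$$
C(d,\bv):=\{x\in X_d\colon F(T^{jd}x)=v_j\text{ for all }j\}
$$
are open and closed. If $\mu'(C(d,\bv))>0$, then $\bv$ occurs in $f$ at step $d$ on a set of positions of positive upper density. There are countably many such sets, so we can choose an ergodic component $\mu$ of $\mu'$ that vanishes on all those that are $\mu'$-null.

Let $\bv\in\CW_d$, and define the sets $E_p$ of Lemma~\ref{L:entropy} in the system $X_d$. By the definition of $\CW_d$ we have $\E_{p\in\P}\,\mu_d(E_p)>0$. Partial summation gives $\sum_p\mu_d(E_p)/p=\infty$. So for some prime $p$ the set $E_p\cap X_{dp}=C(dp,\bv)$ has positive measure for $\mu$, and hence for $\mu'$.
\end{proof}

\section{Proof of the ergodic statement}

It remains to prove Proposition~\ref{P:dichotomy}.

\subsection{Conditional expectations on nilsystems}
The point of Part (ii) below is that the modulus of continuity does not depend on the positions $k_i$.

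\begin{lemma}\label{L:nil}
Let $(Z,m_Z,\tau)$ be an ergodic nilsystem with $r$ components and prime joining $\nu_Z$.
\begin{enumerate}[(i)]
\item If $(g,r)=1$, then $\Delta_g$ preserves $\nu_Z$.
\item Fix $t\in\N$ and a finite set $\mathcal F$ of continuous functions $Z\to[0,1]$. Then the functions
$$
\E_{\nu_Z}\Big(\prod_{i=1}^t\psi_i(z_{k_i})\,\Big|\,z_0\Big),\qquad \psi_i\in\mathcal F,\ k_i\in\Z,
$$
have continuous versions, and these form an equicontinuous family on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $c(n)$ be as in Theorem~\ref{T:nil} and let $b\in\N$. Apply Part (ii) of that theorem to $\tau^r$ on each component, with the functions $\phi_k\circ\tau^{kgb}$. This gives
$$\E_{n\in\N}\,c(grn+gb)=\E_{n\in\N}\,c(rn+gb).$$
Average over the invertible classes $b$ modulo $r$, which are permuted by multiplication by $g$. By Theorem~\ref{T:nil}(iii), used for the index sets $gI$ and $I$, we get $\E_{p\in\P}\,c(gp)=\E_{p\in\P}\,c(p)$.

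For (ii), write $Z=L/\Gamma$. We first check that $\nu_Z$ is invariant under the diagonal action of $L^0$. Let $\lambda$ be defined like $\nu_Z$, but with an average over all $n\in\N$. It is invariant under this action by Theorem~\ref{T:nil}(i). Let $\kappa\colon Z\to\Z/r\Z$ be locally constant with $\kappa(\tau z)=\kappa(z)+1$. At the point $(\tau^{kn}z)_{k\in\Z}$ the function $\kappa(z_1)-\kappa(z_0)$ takes the value $n\bmod r$. So by Theorem~\ref{T:nil}(iii), $\nu_Z$ is obtained by conditioning $\lambda$ on the set where this function is invertible. That set is $L^0$-invariant, which proves the claim.

Let $\theta$ be one of the functions in (ii). By invariance, $\theta\circ\gamma=\E_{\nu_Z}(\prod_i\psi_i(\gamma z_{k_i})|z_0)$ for $\gamma\in L^0$. Hence
\begin{equation}\label{E:modulus}
\|\theta\circ\gamma-\theta\|_{L^\infty(m_Z)}\leq t\max_{\psi\in\mathcal F}\|\psi\circ\gamma-\psi\|_\infty ,
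\end{equation}
and the right hand side tends to $0$ as $\gamma$ tends to the identity. Thus $\theta$ is the $L^\infty$ limit of its convolutions with a continuous, compactly supported approximate identity on $L^0$. The maps $\gamma\mapsto\gamma z$ from $L^0$ to $Z$ are open, so these convolutions are continuous, and $\theta$ has a continuous version. For the same reason \eqref{E:modulus} implies equicontinuity.
\end{proof}

\subsection{Progressions with random steps}
Fix an arithmetic system and $K\in\N$. Let $Q$ be the product of the primes up to $K$, and let $M$ be a multiple of $K!\,Q$. Choose $b$ uniformly among the residues modulo $M$ that are coprime to $Q$, and put $g:=\gcd(b,M)$. We write $\E_g$ for the expectation over this random divisor of $M$. For bounded measurable $\Phi$ on $X^\Z$ define a function on $X$ by
$$
\CD\Phi:=\E_g\,\E_\nu(\Phi\circ\Delta_g\,|\,x_0).
$$
For a nilsystem $Z$ we define $\CD_Z$ in the same way, using $\nu_Z$. These are positive linear operators that depend on $K$ and $M$.

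\begin{definition}
A \emph{model} consists of a factor map $\zeta\colon X\to Z$ to an ergodic nilsystem and continuous functions $\psi_a\colon Z\to[0,1]$, $a\in\CA$. Its \emph{error} is $\int e\,d\mu$, where
$$
e:=\sum_{a\in\CA}\big|\E(\mathbf 1_{F=a}|\CZ)-\psi_a\circ\zeta\big|.
$$
For a finite set $I\subset\Z\setminus\{0\}$ and a pattern $\bc\in\CA^I$ we let
$$
\Phi_\bc:=\prod_{k\in I}\mathbf 1_{F(x_k)=c_k},\qquad\Psi_\bc:=\prod_{k\in I}\psi_{c_k}(z_k).
$$
\end{definition}

By Theorem~\ref{T:HK} there are models of arbitrarily small error. The next lemma shows that a model remains accurate when we condition on $x_0\in X_M$, however large $M$ is.

\begin{lemma}\label{L:approx}
Let $K,M$ be as above and consider a model of error $\varepsilon$. There exist non-negative $\pi$-measurable functions $e_k$ on $X$, for $0<|k|\leq K$, such that
\begin{equation}\label{E:approx}
|\CD\Phi_\bc-(\CD_Z\Psi_\bc)\circ\zeta|\leq\sum_{k\in I}e_k\qquad\mu\text{-almost everywhere}
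\end{equation}
for all $I\subset[-K,K]\setminus\{0\}$ and $\bc\in\CA^I$. Moreover, for an absolute constant $C$,
\begin{equation}\label{E:error}
\sum_{0<|k|\leq K}\frac1{|k|}\int e_k\,d\mu_M\leq C\varepsilon\log(2K).
\end{equation}
\end{lemma}

\begin{proof}
Put $e_k:=\CD(e(x_k))$. By Theorem~\ref{T:primes}, $\CD\Phi_\bc$ does not change if each factor $\mathbf 1_{F=c_k}$ is replaced by its conditional expectation on $\CZ$. Then \eqref{E:approx} follows from the inequality $|\prod a_k-\prod b_k|\leq\sum|a_k-b_k|$ for numbers in $[0,1]$.

By Lemma~\ref{L:two}(i) we have
$$e_k(x)=\E_g\int\tilde e(\pi(x)+kgu)\,du,$$
so $e_k$ is $\pi$-measurable. The units act transitively on the residues that have a given greatest common divisor with $M$. Hence $gu\bmod M$ is distributed like $b$. Under $\mu_M$ the point $\pi(x)$ is uniform on $M\Zh$. Since $kQ$ divides $M$, it follows that $\pi(x)+kgu$ is uniform on
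$$
U_{|k|}:=\{|k|y\colon y\in\Zh,\ y\bmod Q\text{ is invertible}\},
$$
a set of measure $\varphi(Q)/(|k|Q)$. Therefore
$$
\frac1{|k|}\int e_k\,d\mu_M=\frac Q{\varphi(Q)}\int_{U_{|k|}}\tilde e(y)\,dy .
$$
The sets $U_1,\dots,U_K$ are disjoint, because the valuations of a point of $U_k$ at the primes up to $K$ determine $k$. So the left hand side of \eqref{E:error} is at most $2\varepsilon Q/\varphi(Q)$, and Mertens' estimate finishes the proof.
\end{proof}

\subsection{Finding a word on both sides}
Let $\bw\in\CW_1$ have length $s$. We call a pattern $\bc=(c_k)_{0<|k|\leq K}$ \emph{good} if both $c_{-K}\cdots c_{-1}$ and $c_1\cdots c_K$ contain $\bw$, and we put
$$
\Phi^{\rm good}:=\sum_{\bc\text{ good}}\Phi_\bc .
$$
Let $\alpha>0$ be the $\nu$-probability that $F(x_1)\cdots F(x_s)=\bw$, and set $\delta:=\alpha^2/20$.

\begin{lemma}\label{L:good}
For every $\eta>0$ there exists $K\in\N$ such that the following holds for every multiple $M$ of $K!\,Q$. Outside a $\pi$-measurable set $\Omega_1$ with $\mu_M(\Omega_1)\leq\eta/2$, we have $\CD\Phi^{\rm good}\geq3\delta$ almost everywhere.
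\end{lemma}

\begin{proof}
Fix a model whose error $\varepsilon\leq\alpha/(2s)$ is sufficiently small in terms of $s,\delta,\eta$. Let $r$ be the number of components of $Z$. For $j\in\N$, let $\Phi_j^+$ and $\Psi_j^+$ be the functions attached to the pattern that spells $\bw$ at the positions $j+1,\dots,j+s$. Define $\Phi_j^-$ and $\Psi_j^-$ likewise for the positions $-j-s,\dots,-j-1$. Put
$$
\Phi^{(J)}:=\big(\lE_{j\in[J]}\Phi_j^+\big)\big(\lE_{j\in[J]}\Phi_j^-\big),\qquad
\Psi^{(J)}:=\big(\lE_{j\in[J]}\Psi_j^+\big)\big(\lE_{j\in[J]}\Psi_j^-\big).
$$

All the $\Psi_j^\pm$ are shifts of one function. By the mean ergodic theorem and partial summation, both factors of $\Psi^{(J)}$ converge in $L^2(\nu_Z)$ to the same shift invariant function $\rho$. Theorem~\ref{T:primes} gives
$$
\int\rho\,d\nu_Z=\int\Psi_1^+\,d\nu_Z\geq\int\Phi_1^+\,d\nu-s\varepsilon\geq\frac\alpha2.
$$
Lifting $\rho$ to $X^\Z$ and using Lemma~\ref{L:two}(ii), we see that it is independent of $z_0$. So the functions
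$$\theta_J:=\E_{\nu_Z}(\Psi^{(J)}\,|\,z_0)$$
converge in $L^1(m_Z)$ to the constant $\int\rho^2\,d\nu_Z\geq\alpha^2/4=5\delta$. They are convex combinations of members of a family as in Lemma~\ref{L:nil}(ii), with $t=2s$. Hence they are equicontinuous, and since $m_Z$ has full support the convergence is uniform. Choose $J\geq r$ such that $\theta_J\geq4\delta$ everywhere, and let $K:=J+s$.

Now let $M$ be any multiple of $K!\,Q$. Every value of $g$ is coprime to $Q$, and hence to $r$. By Lemma~\ref{L:nil}(i) we get $\CD_Z\Psi^{(J)}=\theta_J$. Apply \eqref{E:approx} to each product $\Phi_j^+\Phi_{j'}^-$ and average. As $\Phi^{\rm good}\geq\Phi^{(J)}$, this gives
$$
\CD\Phi^{\rm good}\geq4\delta-h,\qquad\text{where}\quad h:=\lE_{j\in[J]}\sum_{i=1}^s(e_{j+i}+e_{-j-i}).
$$
Each $e_k$ appears here for at most $s$ values of $j$, and for those $1/j\leq(s+1)/|k|$. So \eqref{E:error} yields
$$
\int h\,d\mu_M\leq s(s+1)\,\frac{C\varepsilon\log(2J+2s)}{\sum_{j\in[J]}1/j}\leq C_s\,\varepsilon,
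$$
where $C_s$ depends only on $s$ and, in particular, not on $J$. We may therefore assume that the model was chosen with $C_s\varepsilon\leq\delta\eta/2$. By Markov's inequality the set $\Omega_1:=\{h>\delta\}$ has the required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{P:dichotomy}}
Suppose that alternative (i) fails, and let $\bw\in\CW_d$. Then (i) also fails for the system $X_d$, and (ii) for $X_d$ implies (ii) for $X$. So we can assume that $\bw\in\CW_1$. Let $0<\eta<1$ and take $K$ from Lemma~\ref{L:good}.

Let $\mathcal C$ be the set of good patterns that become a word of $\CW$ when some letter of $B$ is inserted at position $0$. Put $\Phi:=\sum_{\bc\in\mathcal C}\Phi_\bc$. Since (i) fails, no pattern in $\mathcal C$ becomes a word of $\CW$ when a letter outside $B$ is inserted.

Let $M$ be a multiple of $K!\,Q$. If $g$ divides $M$, then $X_M\subset X_g$. Hence, for $\nu$-almost every point with $x_0\in X_M$, the word $(F(x_{gk}))_{|k|\leq K}$ belongs to $\CW_g$. It follows that for almost every $x\in X_M$,
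\begin{equation}\label{E:gap}
\CD\Phi(x)=\begin{cases}\CD\Phi^{\rm good}(x)&\text{if }F(x)\in B,\\ 0&\text{if }F(x)\notin B.\end{cases}
\end{equation}

With $K$ fixed, we now choose a second model. From here on $\zeta$, $Z$, $r$, and $\varepsilon$ refer to this model. By Lemma~\ref{L:nil}(ii) the function
$$\theta:=\sum_{\bc\in\mathcal C}\CD_Z\Psi_\bc$$
is continuous on $Z$. By Lemma~\ref{L:approx}, $|\CD\Phi-\theta\circ\zeta|$ is bounded by a $\pi$-measurable function whose $\mu_M$-integral is at most $|\CA|^{2K}KC\varepsilon\log(2K)$. This bound does not involve $M$, and we choose the model so that it is at most $\delta\eta/2$. Then $|\CD\Phi-\theta\circ\zeta|\leq\delta$ almost everywhere outside a $\pi$-measurable set $\Omega_2$ with $\mu_M(\Omega_2)\leq\eta/2$.

Put $M_0:=K!\,Qr$ and let $M$ be a multiple of $M_0$. The set $\Omega:=X_M\setminus(\Omega_1\cup\Omega_2)$ is $\pi$-measurable and $\mu_M(\Omega)\geq1-\eta$. By \eqref{E:gap} and Lemma~\ref{L:good}, for almost every $x\in\Omega$ we have
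\begin{equation}\label{E:final}
\theta(\zeta(x))\geq2\delta\ \text{ if }F(x)\in B,\qquad\theta(\zeta(x))\leq\delta\ \text{ if }F(x)\notin B.
\end{equation}

Next we determine the distribution of $\zeta$ on $\Omega$. Let $\kappa\colon Z\to\Z/r\Z$ be as in the proof of Lemma~\ref{L:nil}. The function $\kappa\circ\zeta-(\pi\bmod r)$ is $T$-invariant, hence constant almost everywhere. So $\zeta$ maps almost all of $X_M$ into a single component $Z_0$. As $\tau^r$ is totally ergodic on each component, an eigenfunction of $Z$ whose eigenvalue is a root of unity is constant on components. Thus for $\psi\in C(Z)$ the function $\E(\psi\circ\zeta|\pi)$ is equal on $X_M$ to the mean of $\psi$ over $Z_0$. Since $\Omega$ is $\pi$-measurable, $\zeta$ sends the normalized restriction of $\mu$ to $\Omega$ to the normalized Haar measure of $Z_0$.

By \eqref{E:final}, the open set $\{z\in Z_0\colon\delta<\theta(z)<2\delta\}$ has measure zero, so it is empty. Since $Z_0$ is connected, either $\theta\geq2\delta$ throughout $Z_0$ or $\theta\leq\delta$ throughout $Z_0$. In the first case \eqref{E:final} shows that $F\in B$ almost everywhere on $\Omega$, and in the second case that $F\notin B$ almost everywhere on $\Omega$. As $\mu_M(\Omega)\geq1-\eta$, alternative (ii) holds. \qed

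\end{document}
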